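# Transitive multiplicative locally testable codes of every rate

Claude

*Autonomous unpublished manuscript*

**Abstract.** Dinur, Liu and Zhang constructed transitive LDPC codes $C_d$ over $\mathbb F_q$ with Reed–Solomon local codes and with $C_d\odot C_{d'}\subseteq C_{d+d'}$. They proved constant rate only for $d>2q/3$, and local testability only for $d<q/4$. We construct a family with the same multiplication law and symmetry that is asymptotically good and locally testable for $d/q$ anywhere in $(0,1)$. Its rate is $(d/q)^6+o_q(1)$ and its relative distance is at least $(1-d/q)^2-o_q(1)$. The main tool is a theorem on Tanner codes over matrix groups: if the local codes are twisted by different powers of Frobenius, the global rate is asymptotically the product of the local rates.

## 1. Introduction

Write $\odot$ for the coordinatewise product and $\operatorname{dist}$ for relative Hamming distance. A family of codes is a *good LTC* if it has constant rate, constant relative distance, and parity checks of bounded weight such that every word $f$ violates an $\Omega(\operatorname{dist}(f,C))$ fraction of the checks. The implied constant is the *soundness*.

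### Previous results

Good LTCs were constructed in [DELLM, PK], without a known multiplication property.

Dinur, Liu and Zhang [DLZ, Theorem 1.3] constructed transitive LDPC codes $C_{n,d}$ on simplicial high-dimensional expanders, with $C_{n,d}\odot C_{n,d'}\subseteq C_{n,d+d'}$. These codes have constant distance for $d<q-\Omega(\sqrt q)$ and constant rate for $d>2q/3$. They are testable with $d+2$ queries when $q$ is prime and $d<q/4$. In the testable range, and in the range where squaring is useful, their lower bound on the dimension is polylogarithmic in the length.

For multiplicative Tanner codes, Kopparty and Tamo [KT] obtained constant rate on graphs of growing degree. Golowich, Tamo and Zhu [GTZ] obtained bounded check weight with dimension and distance $N^{1-\eta}$ at length $N$. The strongest results I know are the following two.

* Gay and Jeronimo [GJ2] construct good multiplicative LTCs on arithmetic cubical complexes, using the sheaves and explicit sections of Li, Li, Han and Liu [LLHL].
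* Anqi Li [Li, Theorem 1.3] constructs *transitive* good LTCs with $C_1\odot C_2\subseteq C_3$ on simplicial complexes. Over $\mathbb F_q$, with $q$ queries, her bounds are rate $\frac34q^{-960}$, distance $\Omega(q^{-6})$ and soundness $q^{-31}$. The factors $C_1,C_2$ depend on different local variables, so her theorem does not cover squares or higher powers.

### New results

Let $r\ge4$ be a power of $2$ and let $q=r^2$. Call $d$ *admissible* if $0\le d<q$ and $2(r+1)$ divides $d$. Then $q-d\ge r+2\ge6$.

**Theorem 1.** Let $n\ge6$ and $G=\mathrm{PGL}_2(\mathbb F_{q^n})$. For each admissible $d$ there is an explicit linear code $C_{n,d}\subseteq\mathbb F_q^G$ with the following properties. Here $\delta=d/q$, and all implied constants are absolute.

1. **Rate.** The rate is $\delta^6+O(q^{-1/2})$.
2. **Distance.** The relative distance is at least $(1-\delta)^2-O(q^{-1/12})$.
3. **LDPC and local testability.** The code is defined by checks of weight at most $2d+2$, with each coordinate in $O(q)$ checks. For $d\le q/2-2$ it is a Tanner code with Reed–Solomon local codes, and the checks have weight at most $d+2$. Whenever $\delta\le1-20q^{-1/36}$, every word $f$ violates at least a $\operatorname{dist}(f,C_{n,d})/(112q^4)$ fraction of the checks.
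4. **Multiplication.** If $d+d'<q$, then $C_{n,d}\odot C_{n,d'}\subseteq C_{n,d+d'}$.
5. **Symmetry.** Left multiplication by $G$ preserves every $C_{n,d}$. This action is simply transitive on the coordinates.

**Corollary 2.** For every $m\ge1$ and $\eta>0$ there are good LTCs $C^{(1)},\dots,C^{(m)}$ over a fixed field, with a common transitive symmetry group, such that $C^{(i)}\odot C^{(j)}\subseteq C^{(i+j)}$ for $i+j\le m$ and $C^{(j)}$ has rate at least $(j/m)^6-\eta$.

To deduce this, fix a small $\varepsilon>0$ and then a large $q$. Let $d$ be the largest admissible number below $(1-\varepsilon)q/m$, and take $C^{(j)}=C_{n,jd}$ with $n\to\infty$.

In particular, there are transitive good LTCs of rate $1-\eta$. There are also transitive good LTCs of rate $1/64-\eta$ whose squares lie in a transitive good LTC. To my knowledge both statements are new, as are the transitive hierarchy for every $m$ and the asymptotically exact rate.

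For a direct comparison with [Li], take $d\approx q/5$ and the triple $(C_{n,d},C_{n,d},C_{n,2d})$. It uses the same alphabet and fewer queries, and has better soundness. Its rates and distances are bounded below by absolute constants, instead of negative powers of $q$.

The rate argument also applies to the complexes of [DLZ]. There the triangles are the elements of a group $G\le\mathrm{SL}_3(\mathbb F_q[t]/(\varphi))$. The edges are the cosets of three subgroups $\{I+\alpha tE_i:\alpha\in\mathbb F_q\}$, where $E_0,E_1,E_2$ are off-diagonal matrix units. We change only the order of the triangles around each edge.

**Theorem 3.** Let $q=r^3$, where $r$ is any prime power. Consider the functions $f:G\to\mathbb F_q$ for which $\alpha\mapsto f(g(I+\alpha^{r^i}tE_i))$ has degree at most $d$, for all $g$ and $i$. There is $s=O(q^{2/3})$, independent of $\varphi$, such that for $s\le d<q$ the rate of this code lies between
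$$\Big(\frac{d+1-s}{q}\Big)^3\quad\text{and}\quad\Big(\frac{d+1+s}{q}\Big)^3 .$$

After this reordering, constant rate begins at $d=O(q^{2/3})$ instead of $2q/3$. The proofs of distance, multiplication and symmetry in [DLZ] apply unchanged.

**Scope.** The codes of Theorem 1 live on a three-dimensional cubical coset complex and need a large constant alphabet, whereas those of [Li] are simplicial and have a binary version. I do not claim that the codes of Theorem 3 are testable, and I do not determine the rate of the untwisted codes of [DLZ].

**Borrowed ideas.** Frobenius reindexing of local Reed–Solomon codes appears in [GJ1], where it makes the local codes compatible. Section 2 uses a Lang cover as in [DL], a dimension-free ramification estimate in the spirit of [Fo], and the contraction property of Cartier operators familiar from Christol's theorem [Ch]. Section 5 follows Sarnak–Xue [SX] and Sipser–Spielman [SS]. Section 6 adapts the plane test for tensor codes [BS, Vi] and the local correction argument of [DELLM, DLZ].

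## 2. The rate of Frobenius-twisted Tanner codes

In this section $r$ is a power of any prime $p$, and $q=r^k$ with $k\ge2$. For a matrix $M$ in characteristic $p$ and a power $a$ of $p$, let $M^{(a)}$ be the entrywise $a$-th power. This operation respects sums and products.

Fix a positive integer $c_0$ and a group $G\le\mathrm{GL}_N(\mathbb F_q)$. For each $0\le i<k$ we are given the following data.

* A squarefree form $\Delta_i\in\mathbb F_q[X_{i0},\dots,X_{im_i}]$ with $1\le m_i,\deg\Delta_i\le c_0$. Let $B_i$ be the coordinate ring of the affine variety $\mathbb P^{m_i}\setminus\{\Delta_i=0\}$, and let $U_i$ be its set of $\mathbb F_q$-points. Put
$$B_i(s)=\{P/\Delta_i^s: P\text{ a form of degree }s\deg\Delta_i\}.$$
These are the elements of $B_i$ with poles of order at most $s$. Let $\mathcal P_i(s)$ be the space of functions they induce on $U_i$.
* A matrix $\rho_i\in\mathrm{GL}_N(B_i)$ such that the entries of $\rho_i^{\pm1}$ lie in $B_i(c_0)$. Put $h_i=\rho_i^{(r^i)}$. We assume that $h_i$ maps $U_i$ bijectively onto a subgroup of $G$. This makes $U_i$ a group.

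If $\Delta_i$ has coefficients in $\mathbb F_p$, then a map $z\mapsto\rho(z^{r^i})$ has the form $\rho_i^{(r^i)}$: take $r^i$-th roots of the coefficients of $\rho$. This is how we apply the setup.

For linear codes $L_i\subseteq\mathbb F_q^{U_i}$ define
$$\mathcal T(L)=\{f:G\to\mathbb F_q\ :\ (z\mapsto f(gh_i(z)))\in L_i\text{ for all }g,i\}.$$

**Theorem 4.** There is an integer $s=O_{k,c_0}(q/r)$, independent of $N$ and $G$, with the following property. Suppose that $L_i\odot\mathcal P_i(s)\subseteq L_i'$ and that $L_i'$ is invariant under left translation, for every $i$. Then
$$\operatorname{rate}\mathcal T(L')\ge\prod_i\operatorname{rate}L_i,\qquad \operatorname{rate}\mathcal T(L)\le\prod_i\operatorname{rate}L_i'.$$

We compare the Tanner code on $G$ with the tensor code on $U=\prod_iU_i$ by working on $G\times U$. An *$i$-block* is a set $\{(gh_i(z_i),z):z_i\in U_i\}$, where $g$ and the coordinates $z_j$ with $j\ne i$ are fixed. We parametrize it by $z_i$.

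A function on $G\times U$ has *degree at most $s$* if its restriction to every $i$-block lies in $\mathcal P_i(s)$, for all $i$. Degree bounds add under multiplication.

**Proposition 5.** For some $s_1=O_{k,c_0}(q/r)$, each of the following extends to a function of degree at most $s_1$ on $G\times U$:

(a) any function on a fibre $\{g_0\}\times U$;

(b) any function on a fibre $G\times\{z^0\}$.

*Proof of Theorem 4 from Proposition 5.* Take $s=2s_1$. Extend scalars to $\overline{\mathbb F}_q$, which changes no dimension.

By (b), for each $z$, a nonempty Zariski-open set of $|G|$-tuples of functions of degree at most $s_1$ restricts to a basis of the functions on $G\times\{z\}$. So one tuple $(\phi_a)$ works for every $z$. Similarly, by (a), there are $|U|$ functions $\psi_b$ of degree at most $s_1$ that restrict to a basis on every $\{g\}\times U$.

Suppose that $\Phi$ restricts to a word of $L_i'$ on every $i$-block, for all $i$. We claim that
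$$\sum_g\Phi(g,\cdot)\in\bigotimes_iL_i',\qquad \sum_z\Phi(\cdot,z)\in\mathcal T(L').$$
For the first sum, replace the summation variable $g$ by $gh_i(z_i)$. For the second, evaluate at $gh_i(y)$ and replace the summation variable $z_i$ by $z_iy$. Since $gh_i(y)=gh_i(z_i)^{-1}h_i(z_iy)$, each summand, as a function of $y$, is a left translate of a block restriction. This proves the claim.

Given $f_1,\dots,f_{|G|}\in\bigotimes_iL_i$, form $\Phi(g,z)=\sum_af_a(z)\phi_a(g,z)$, and then the $|U|$ functions
$$g\longmapsto\sum_z\Phi(g,z)\psi_b(g,z).$$
Both steps are linear and injective, by the basis properties. By the claim, the resulting functions lie in $\mathcal T(L')$. Hence $|G|\prod_i\dim L_i\le|U|\dim\mathcal T(L')$.

Exchanging the roles of the two projections gives an injection $\mathcal T(L)^{|U|}\to(\bigotimes_iL_i')^{|G|}$. This is the second inequality. ∎

*Proof of Proposition 5(a).* Fix $i$ and a matrix position $(a,b)$. Put
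$$\psi(g,z)=(\rho_i(z_i)^{-1})_{ab},\qquad \omega(g,z)=\big((g_0^{-1}g\,h_i(z_i)^{-1})_{ab}\big)^{r^{k-1-i}}.$$
The function $\psi$ has degree at most $c_0$, and $\omega$ is constant on $i$-blocks. On an $l$-block with $l\ne i$, $\omega$ is a linear combination of $r^j$-th powers of entries of $\rho_l(z_l)$, where $j\equiv l-i-1\pmod k$ and $0\le j\le k-2$. So $\omega$ has degree at most $c_0q/r^2$.

On $\{g_0\}\times U$ we have $\omega=\psi^{q/r}$. Therefore, for $\gamma\in\mathbb F_q$, the function
$$1-(\psi-\gamma)^{q/r-1}(\omega-\gamma^{q/r})^{r-1}$$
has degree at most $2c_0q/r$ and restricts on this fibre to the indicator of $\psi=\gamma$.

A maximal linearly independent set of entries of $\rho_i^{-1}$ separates the points of $U_i$, and it has at most $\dim B_i(c_0)=O_{c_0}(1)$ members. So the indicator of any point of the fibre is a product of $O_{k,c_0}(1)$ such functions. ∎

*Proof of Proposition 5(b).* We use two standard facts about a finite étale algebra $A$ over a normal Noetherian domain $B$.

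* $A$ is the integral closure of $B$ in a finite product of finite separable extensions of $\operatorname{Frac}B$.
* If $B$ is a localization of $\mathbb F_q[x_1,\dots,x_m]$, then every $f\in A$ is uniquely a sum $\sum_{u\in\{0,\dots,p-1\}^m}x^uf_u^p$ with $f_u\in A$.

**Step 1: a cover.** Let $B=\bigotimes_iB_i$ and $\mathcal K=\operatorname{Frac}B$. Put
$$a_i=\rho_i^{-1}\rho_i^{(q)},\qquad W=a_0\,a_1^{(r)}\cdots a_{k-1}^{(r^{k-1})},\qquad A=B[Y,1/\det Y]/(Y^{(q)}-YW),$$
where $Y$ is an $N\times N$ matrix of variables. Since $(\det Y)^{q-1}=\det W$ is a unit of $B$, the entries of $Y$ generate $A$, and $A$ is finite over $B$. The differential of the equations is $dY\mapsto-dY\cdot W$, which is invertible, so $A$ is étale over $B$. Put $\mathcal L=A\otimes_B\mathcal K$.

At a point $z\in U$ every $a_i$ equals $I$, so the fibre of $A$ is the ring of all functions $\mathrm{GL}_N(\mathbb F_q)\to\mathbb F_q$. Thus elements of $A$ define functions on $G\times U$, with arbitrary values on any one fibre. We must lower their pole orders without changing those values.

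**Step 2: equations with small poles.** Read indices modulo $k$, and put
$$V_i=a_{i+1}a_{i+2}^{(r)}\cdots a_{i+k-1}^{(r^{k-2})},\qquad M_i=\rho_i^{(q/r)}\,V_i\,(\rho_i^{-1})^{(q/r)}.$$
The matrix $V_i$ does not involve the $i$-th group of variables. We claim that, for every $i$, the algebra $A$ is generated over $B$ by the entries of an invertible matrix $Z_i$ with
$$Z_i^{(q)}=Z_iM_i.\tag{1}$$

Observe first that if $S$ is an invertible generating matrix and $S^{(q)}=SM^{(r)}$ with $M\in\mathrm{GL}_N(B)$, then $Z=S^{(q/r)}M^{-1}$ satisfies $Z^{(r)}=S$ and $Z^{(q)}=ZM$. In particular, $Z$ also generates.

The matrix $Y_0=Y$ satisfies $Y_i^{(q)}=Y_ia_iV_i^{(r)}$ for $i=0$. Given such a $Y_i$, apply the observation to $S=Y_ia_i$ and $M=V_ia_i^{(q/r)}=a_{i+1}V_{i+1}^{(r)}$. This gives $Y_{i+1}$. Applying the observation instead to $S=Y_i\rho_i^{-1}$ and $M=M_i$ gives (1).

**Step 3: differentiation raises pole orders by $O(q/r)$.** Renumber coordinates so that $X_{i0}(z^0)\ne0$ for all $i$. Let $x_1,\dots,x_m$ be all the affine coordinates $X_{ij}/X_{i0}$ with $j\ge1$, so $m\le kc_0$. Let $\mathcal V$ be the finite set of prime divisors of $\prod_i\mathbb P^{m_i}$ given by the irreducible factors of the forms $X_{i0}\Delta_i$.

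Identify a prime divisor with its valuation $v$, and let $O_v\subset\mathcal K$ be its valuation ring, with uniformizer $\varpi$. For $f\in\mathcal L$, let $\nu_v(f)$ be the least integer $j$ such that $\varpi^jf$ is integral over $O_v$, with $\nu_v(0)=-\infty$.

Put $\ell=2c_0q/r$ and $\Lambda=4\ell+1$. We claim that
$$\nu_v(\partial f)\le\nu_v(f)+\Lambda\qquad(f\in\mathcal L,\ v\in\mathcal V,\ \partial=\partial/\partial x_j).\tag{2}$$

Suppose $v$ belongs to the $i$-th factor, and write $Z=Z_i$ and $M=M_i$. All entries of $M^{\pm1}$ have valuation at least $-\ell$, since $V_i$ does not involve that factor.

Let $\theta:\mathcal K\to\mathcal K[[\tau]]$ be the substitution $x_j\mapsto x_j+\varpi^\Lambda\tau$. Then
$$\theta(b)\in b\,\big(1+\varpi^{\Lambda-1}\tau O_v[[\tau]]\big)\qquad(b\in\mathcal K).\tag{3}$$
By multiplicativity it suffices to check this for an irreducible polynomial $b$, where it follows if all Hasse derivatives of $b$ have valuation at least $v(b)-1$. If $v$ is a divisor of the affine chart, this holds because $v(b)\le1$. If $v$ is given by $X_{i0}$, it holds because differentiation does not raise degrees.

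Fix a field factor $\mathcal L_0$ of $\mathcal L$ and an extension of $v$ to it, with valuation ring $O$ and uniformizer $\varpi_0$. By separability and Hensel's lemma, $\theta$ extends to a homomorphism $\mathcal L_0\to\mathcal L_0[[\tau]]$ with $\theta(f)=f+\varpi^\Lambda(\partial f)\tau+\cdots$.

Write $\theta(Z)=Z(I+E)$, where $E$ has zero constant term. Equation (1) gives
$$E=ME^{(q)}\theta(M^{-1})+M\big(\theta(M^{-1})-M^{-1}\big).$$
By (3), the coefficients of the last term have valuation at least $2\ell$. Each coefficient of the first term involves only earlier coefficients of $E$. Since $2\ell q-2\ell\ge2\ell$, induction shows that all coefficients of $E$ have valuation at least $2\ell$.

Every $f\in\mathcal L$ is a polynomial over $\mathcal K$ in the entries of $Z$. Hence the coefficients of $\theta(f)$ have valuations bounded below.

Now suppose $f$ is integral over $O_v$. By (3), $\theta(f)$ satisfies a monic equation over $O_v[[\tau]]$. If $\theta(f)\notin O[[\tau]]$, write $\theta(f)=\varpi_0^{-a}F$ with $a>0$ and with $F\in O[[\tau]]$ nonzero modulo $\varpi_0$. The monic equation then makes $F$ nilpotent in the domain $(O/\varpi_0)[[\tau]]$, a contradiction.

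So $\varpi^\Lambda\partial f\in O$ for every choice of $\mathcal L_0$ and $O$, which means that $\varpi^\Lambda\partial f$ is integral over $O_v$. For general $f\neq0$, write $f$ as $\varpi^{-\nu_v(f)}$ times an integral element. The Leibniz rule and (3) then give (2).

**Step 4: contraction.** Let $A'$ be the restriction of $A$ to the chart where all $X_{i0}\ne0$. For $f\in A'$ write $f=\sum_ux^uf_u^p$ with $f_u\in A'$. Then
$$f_u^p=(-1)^m\,\partial_1^{p-1}\cdots\partial_m^{p-1}\big(x_1^{p-1-u_1}\cdots x_m^{p-1-u_m}f\big).$$
We have $\nu_v(x_j)\le1$ and $\nu_v(f_u)=\lceil\nu_v(f_u^p)/p\rceil$. With $s_0=m(\Lambda+1)+1$, inequality (2) therefore gives
$$\nu_v(f_u)-s_0\le(\nu_v(f)-s_0)/p\qquad(v\in\mathcal V).$$

Take $f\in A$ with the prescribed values over $z^0$, and iterate. For a sufficiently large power $Q$ of $q$ we obtain
$$f=\sum_{u\in\{0,\dots,Q-1\}^m}x^uf_u^Q,\qquad \nu_v(f_u)\le s_0\quad(v\in\mathcal V).$$
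On the fibre over $z^0$ we have $f_u^Q=f_u$. Put
$$\chi=\prod_i\big(X_{i0}^{\deg\Delta_i}/\Delta_i\big)^{s_0},\qquad \phi=\frac{\chi}{\chi(z^0)}\sum_ux(z^0)^uf_u .$$
Then $\phi$ has the prescribed values over $z^0$. Moreover $\nu_v(\phi)\le2s_0$ along the factors of the $\Delta_i$, and $\nu_v(\phi)\le0$ along every other prime divisor.

Consequently, in the characteristic polynomial $T^D+b_1T^{D-1}+\dots+b_D$ of $\phi$ over $\mathcal K$, we have $b_j\in\bigotimes_iB_i(2s_0j)$. In particular $\phi\in A$.

**Step 5: restriction to a block.** Fix $g\in G$ and points $z_j\in U_j$ for $j\ne i$. Specializing at these points sends $W$ to $a_i^{(r^i)}=h_i^{-1}h_i^{(q)}$. So $Y\mapsto gh_i$ extends the specialization $B\to B_i$ to a homomorphism $A\to B_i$.

The image of $\phi$ represents its restriction to the corresponding $i$-block. This image satisfies a monic equation whose $j$-th coefficient lies in $B_i(2s_0j)$, so its poles have order at most $2s_0$. Thus $\phi$ has degree at most $2s_0=O_{k,c_0}(q/r)$. ∎

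*Proof of Theorem 3.* View $G$ inside $\mathrm{GL}_{3\deg\varphi}(\mathbb F_q)$. Take $k=3$, $m_i=c_0=1$, $\Delta_i=X_{i0}$ and $h_i(\alpha)=I+\alpha^{r^i}tE_i$. Then $U_i=(\mathbb F_q,+)$, and $\mathcal P_i(s)$ is the translation-invariant Reed–Solomon code of degree $s$. Apply Theorem 4 to the pairs of degrees $(d-s,d)$ and $(d,d+s)$. ∎

## 3. The codes of Theorem 1

From now on $q=r^2$ is even and $d$ is admissible. Let $R=\mathbb F_{q^n}=\mathbb F_q(t)$ and $G=\mathrm{PGL}_2(R)$. Fix four points of $\mathbb P^1(R)$:
$$\pi_0=\infty,\qquad\pi_1=0,\qquad\pi_2=1,\qquad\pi_3=t.$$
For distinct $a,b,c\in\{0,1,2,3\}$, define the following.

* For $\alpha\in\mathbb F_q^\times$, let $T_{ab}(\alpha)\in G$ be the class of the linear map with eigenvalue $\alpha$ on $\pi_a$ and eigenvalue $1$ on $\pi_b$. These elements form a group $T_{ab}$ of order $q-1$, and $T_{ba}(\alpha)=T_{ab}(\alpha^{-1})$.
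* Let $\iota_{a;bc}\in G$ fix $\pi_a$ and exchange $\pi_b$ and $\pi_c$.
* Let $\sigma_{ab}=r$ if $0\in\{a,b\}$, and $\sigma_{ab}=1$ otherwise.

Admissibility gives
$$\alpha^{\sigma d/2}=\alpha^{d/2}\qquad(\alpha\in\mathbb F_q^\times,\ \sigma\in\{1,r\}).\tag{4}$$

**Definition.** The code $C_{n,d}$ consists of the functions $f:G\to\mathbb F_q$ that satisfy the following conditions for all $g\in G$ and all distinct $a,b,c$.

* **(L)** There is a polynomial $P_{g,ab}$ of degree at most $d$ such that
$$\alpha^{d/2}f(gT_{ab}(\alpha))=P_{g,ab}(\alpha^{\sigma_{ab}})\qquad(\alpha\in\mathbb F_q^\times).$$
* **(M)** $P_{g,ab}(0)=P_{g\iota_{a;bc},\,ac}(0)$.

The polynomials in (L) are unique, and they multiply when codewords multiply. Both conditions are invariant under left translation. This proves parts 4 and 5 of Theorem 1.

By (4), condition (L) says that $f(gT_{ab}(\alpha))$ lies in the span of the functions $\alpha^{\sigma_{ab}j}$ with $|j|\le d/2$. So it depends only on the coset $gT_{ab}$, where it imposes a Reed–Solomon code of length $q-1$ and dimension $d+1$.

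### Lines, planes and boxes

Call the six unordered pairs $ab$ *colours*. The *opposite* $\bar e$ of a colour $e$ is the complementary pair. For a set $I$ of pairwise non-opposite colours, let $K_I=\langle T_e:e\in I\rangle$. A coset $gK_I$ is a *line*, *plane* or *box* of type $I$, according as $|I|=1$, $2$ or $3$.

There are twelve plane types and eight box types. The box types are the four *stars* (three pairs with a common index) and the four *triangles* $\{ab,bc,ca\}$. Each plane lies in two boxes and each line lies in four. Boxes, planes, lines and group elements are the vertices, edges, squares and cubes of the underlying complex.

We identify a box with $K_I$ by a left translation.

**Lemma 6.** Each box can be identified with a grid $\Omega^3$ minus a set of *holes*, with one grid direction for each of its colours:

* for a star, $\Omega=\mathbb F_q$ and the holes are the solutions of $x_1+x_2+x_3=1$;
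* for a triangle, $\Omega=\mathbb P^1(\mathbb F_q)$ and the holes are the triples with a repeated entry.

There are also a nowhere-zero function $w$ on the box and MDS codes $E_e\subseteq\mathbb F_q^\Omega$ of dimension $d+1$ such that the following hold.

(a) The lines and planes in the box are its nonempty intersections with axis-parallel grid lines and grid planes. In particular, each plane is a $q\times q$ array with one hole in each row and column.

(b) Condition (L) holds on a line of colour $e$ if and only if $w^{d/2}f$ agrees there with a word of $E_e$. This word is unique.

(c) Given (L), condition (M) holds in a plane if and only if the row word and the column word agree at each of the $q$ holes of its array.

*Proof.* **Star at $a$.** Conjugate so that $\pi_a=\infty$, and call the other three points $u_1,u_2,u_3$. They are affinely independent over $\mathbb F_q$, because the cross-ratio of the four points is not in $\mathbb F_q$. For $x\in\mathbb F_q^3$ with $w(x):=1-\sum_jx_j\ne0$, put
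$$g_x(z)=w(x)z+\sum_jx_ju_j.$$
These maps are distinct.

The $j$-th torus acts by $z\mapsto\alpha z+(1-\alpha)u_j$. Right multiplication by this element sends $x$ to $x+(1-\alpha)w(x)\mathbf e_j$, and multiplies $w$ by $\alpha$. Let $E_e$ consist of the polynomials of degree at most $d$ in $x_j^{\sigma_e}$. Since $x_j$ is an affine function of $\alpha$ along the line, (b) follows.

The word on this line takes the value $w(x)^{d/2}P(0)$ at the hole $x+w(x)\mathbf e_j$, where $P$ is the polynomial in (L). The involution exchanging $u_j$ and $u_l$ is the translation by $u_j-u_l$. It sends $x$ to $x+w(x)(\mathbf e_j-\mathbf e_l)$. This point has the same value of $w$, and its line in direction $l$ has the same hole. This gives (c).

**Triangle on $a,b,c$.** Conjugate so that the three points are $\mathbb F_q$-rational. Identify $g\in\mathrm{PGL}_2(\mathbb F_q)$ with $(g\pi_a,g\pi_b,g\pi_c)$. Represent these points by vectors $\xi_a,\xi_b,\xi_c\in\mathbb F_q^2$, and put
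$$w=\det(\xi_a,\xi_b)\det(\xi_b,\xi_c)\det(\xi_c,\xi_a).$$
Let $E_{ab}$ consist of the binary forms of degree $d$ in $\xi_c^{(\sigma_{ab})}$, and similarly for the other colours. By (4), both these words and $w^{d/2}$ are homogeneous of degree $d$ in $\xi_c$. So we may fix representatives to define the codes, and rescale them freely when checking (b) and (c).

Scale so that $\xi_c=\xi_a+\xi_b$, and put $\omega=\det(\xi_a,\xi_b)$. Then
$$gT_{ab}(\alpha)=(\xi_a,\ \xi_b,\ \alpha\xi_a+\xi_b),\qquad g\iota_{a;bc}T_{ac}(\alpha)=(\xi_a,\ \alpha\xi_a+\xi_b,\ \xi_b),$$
and $w=\omega^3\alpha$ on both lines. This gives (b). At the common hole $(\xi_a,\xi_b,\xi_b)$, the values of the two line words are $\omega^{3d/2}$ times the two sides of (M). This gives (c).

In both cases the displayed set contains the identity, and the torus orbits are its intersections with grid lines. Its intersection with each grid plane is connected by such lines, and so is the whole set. So these sets are the stated cosets, which proves (a). ∎

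For a plane or box $S$, let $C(S)$ be the code defined by conditions (L) and (M) on the lines and planes of $S$. Lemma 6 has two immediate consequences.

* For a plane $\Pi$, a function $f$ lies in $C(\Pi)$ exactly when $w^{d/2}f$ extends to a word of $E_e\otimes E_{e'}$ on the grid plane. The extension is unique.
* For a box $S$, the map $F\mapsto w^{-d/2}F|_S$ embeds $E_e\otimes E_{e'}\otimes E_{e''}$ in $C(S)$.

**Lemma 7.** If $d\le q/2-2$, then (L) on the lines of a plane implies (M) in that plane.

*Proof.* Label the array so that its holes are on the diagonal, and fix a hole $(x,x)$. Choose disjoint sets $A,B$ of $d+1$ labels, both avoiding $x$. Let $F$ be the tensor codeword that agrees with $w^{d/2}f$ on $A\times B$.

Then $F$ agrees with the row words indexed by $A$ and with the column words indexed by $B$. Hence it agrees with $w^{d/2}f$ on $A\times\{x\}$ and on $\{x\}\times B$. So both words through $(x,x)$ are restrictions of $F$. ∎

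**The checks.** Choose $d+1$ positions on each line, and express every other value on the line in terms of them. This gives at most $6|G|$ checks of weight at most $d+2$.

If $d>q/2-2$, also use the chosen positions to express the $q$ conditions of Lemma 6(c) in each plane. This gives $12|G|/(q-1)\le|G|$ further checks of weight at most $2d+2$.

Each coordinate is in $O(q)$ checks. The list can be computed in time polynomial in $|G|$.

## 4. Rate

Let $K_0$ be the group of the triangle on $1,2,3$, and let $K_1$ be the group of the star at $0$. Together they involve all six colours, and exactly those of $K_1$ are twisted. Let $L_i(d)$ be the code on $K_i$ defined by (L) alone. It is left-invariant, and
$$(d+1)^3\le\dim L_i(d)\le(d+3)^3.\tag{5}$$
The lower bound comes from the embedded tensor code.

For the upper bound, fix $\Omega_0\subseteq\Omega$ of size $d+3$. A grid line that meets the box has at most two holes. So a word that vanishes on the part of the box in $\Omega_0^3$ vanishes successively on the parts in $\Omega\times\Omega_0^2$, in $\Omega^2\times\Omega_0$, and in $\Omega^3$.

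Each $K_i$ is the group of units, modulo scalars, of a four-dimensional $\mathbb F_q$-subalgebra of $M_2(R)$. For a suitable $\gamma\in\mathrm{GL}_2(R)$, the general elements of these algebras are
$$A_0(X)=\gamma\begin{pmatrix}X_0&X_1\\X_2&X_3\end{pmatrix}\gamma^{-1},\qquad A_1(X)=\begin{pmatrix}X_1&X_2+X_3t\\0&X_0\end{pmatrix}.$$
Put $\Delta_i=\det A_i$, which is a squarefree quadratic form over $\mathbb F_2$.

Embed $G$ in $\mathrm{GL}_{4n}(\mathbb F_q)$ by its conjugation action on $M_2(R)$. Conjugation by $A_i(X)$, and its inverse, have matrix entries in $B_i(1)$. So Theorem 4 applies with $k=2$, $c_0=3$, and $h_i(z)$ equal to the class of $A_i(z^{r^i})$.

The element $T_{ab}(\alpha)$ is represented by a matrix in the relevant algebra that is affine in $\alpha$ and has determinant $\alpha$. Hence, along a line in $K_i$, the parameter $z$ has homogeneous coordinates that are affine in $\alpha^{\sigma_{ab}}$, and $\Delta_i(z)$ is proportional to $\alpha^{\sigma_{ab}}$. So a function in $\mathcal P_i(s)$ restricts to a combination of the $\alpha^{\sigma_{ab}j}$ with $|j|\le s$.

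Enlarge the number $s=O(r)$ of Theorem 4 to a multiple of $r+1$. We then have
$$L_i(d)\odot\mathcal P_i(s)\subseteq L_i(d+2s)\qquad\text{whenever }d+2s<q.$$
Also $(q-1)^3\le|K_i|\le q^3$. By Theorem 4 and (5), the code on $G$ defined by (L) has rate

* at least $(d-2s+1)^6/q^6$ if $d\ge2s$, and
* at most $(d+2s+3)^6/(q-1)^6$ if $d+2s<q$.

In the excluded ranges use the trivial bounds $0$ and $1$. So this rate is always $\delta^6+O(q^{-1/2})$. Imposing (M) lowers it by at most $12/(q-1)$. This proves part 1 of Theorem 1. ∎

## 5. Expansion and distance

Expectations and inner products on $G$ use the uniform probability measure. Put $\lambda=6q^{-1/12}$.

**Lemma 8.** Let $u,u':G\to[0,1]$ have means at most $\mu$. If $u$ is right-invariant under $T_e$ and $u'$ is right-invariant under $T_{\bar e}$, then $\langle u,u'\rangle\le\mu^2+\lambda\mu$.

*Proof.* Let $\mathsf A$ and $\mathsf A'$ average on the right over the two groups. Let $\lambda_0$ be the norm of $\mathsf A\mathsf A'$ on functions of mean zero. It suffices to show that $\lambda_0\le\lambda$.

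In characteristic two, $G\cong\mathrm{SL}_2(R)$. Conjugate so that the two pairs of fixed points are $\{\infty,1\}$ and $\{0,1/y_0\}$. The element $y_0$ is a cross-ratio of the four points, so it generates $R$ over $\mathbb F_q$. Let $\varphi$ be its minimal polynomial, which has degree $n$. The two groups are the reductions modulo $\varphi$ of the following subgroups of $\mathrm{SL}_2(\mathbb F_q[y])$:
$$S=\left\{\begin{pmatrix}\alpha&\alpha+\alpha^{-1}\\0&\alpha^{-1}\end{pmatrix}\right\},\qquad S'=\left\{\begin{pmatrix}\alpha^{-1}&0\\y(\alpha+\alpha^{-1})&\alpha\end{pmatrix}\right\}\qquad(\alpha\in\mathbb F_q^\times).$$

Under the Möbius action, nonidentity elements of $S$ send rational functions of negative degree to functions of degree zero. Nonidentity elements of $S'$ do the reverse. By ping-pong, $S$ and $S'$ generate their free product $\Gamma$, whose coset graph is a $(q-1)$-regular tree.

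Put $L=3n$, and let $\gamma=s_1s_1'\cdots s_Ls_L'$ have independent uniform factors from $S$ and $S'$. Then $\gamma S$ is the endpoint of a simple random walk of length $2L$ on the tree, started at $S$.

Suppose $\gamma_0S$ is at distance $2j$ from $S$. Then the entries of $\gamma_0$ have degree at most $j$. To end at $\gamma_0S$, the walk must make $L+j$ steps towards it, so
$$\Pr[\gamma=\gamma_0]\le4^L(q-1)^{-L-j}.$$

Next, for $j\le3n$, we count the matrices $\left(\begin{smallmatrix}a&b\\c&a'\end{smallmatrix}\right)\equiv I\pmod\varphi$ of determinant one with entries of degree at most $j$. For $j<n$ there is only one. Otherwise, the determinant condition gives $a+a'\equiv2\pmod{\varphi^2}$, so there are at most $q^{j-n+1}q^{n+1}$ choices of $(a,a')$.

If $aa'\ne1$, then $bc$ is a given nonzero polynomial of degree at most $2j$, which leaves at most $q\,4^j$ choices of $(b,c)$. If $aa'=1$, then $a=a'=1$ and $bc=0$, which gives at most $2q^{j+1}$ matrices. The total is at most $2\cdot4^jq^{j+3}$. Since $q\ge16$,
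$$\Pr[\gamma\equiv I]\le\sum_{j=0}^L2\cdot4^jq^{j+3}\cdot4^L(q-1)^{-L-j}\le3q^{3-L}25^L.$$

The operator $\mathsf A\mathsf A'\mathsf A$ is positive semidefinite and commutes with left translation. The trace of its $L$-th power is $|G|\Pr[\gamma\equiv I]$. By the classical character table of $\mathrm{SL}_2$ over a field of even order, every nontrivial irreducible complex representation of $G$ has dimension at least $q^n-1$. Hence
$$(q^n-1)\lambda_0^{2L}\le q^n(q^{2n}-1)\cdot3q^{3-L}25^L.$$
So $\lambda_0^{6n}\le6\cdot5^{6n}q^{3-n}$. For $n\ge6$ this gives $\lambda_0\le6q^{-1/12}$. ∎

*Proof of part 2 of Theorem 1.* The line codes have relative distance $\delta_0=1-d/(q-1)$. Given a nonzero codeword, let $u$ and $u'$ be the indicators of the unions of its nonzero lines of colours $e$ and $\bar e$. Let $\mu>0$ be the larger of their means.

The relative weight of the codeword is at least $\delta_0\mu$, and at most $\langle u,u'\rangle\le\mu^2+\lambda\mu$. Thus $\mu\ge\delta_0-\lambda$, and the weight is at least $\delta_0(\delta_0-\lambda)$. ∎

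## 6. Local testability

Put $\varepsilon=1-d/q$, so that $\varepsilon q\ge6$. The next lemma holds for all admissible $d$ because boxes are three-dimensional.

**Lemma 9.** Suppose each plane $\Pi$ in a box $S$ is given a word $y_\Pi\in C(\Pi)$. Call a line of $S$ a *conflict* if the two planes of $S$ through it disagree on it. If there are $\kappa$ conflicts, then some $y\in C(S)$ satisfies $y|_\Pi=y_\Pi$ for all but at most $18\kappa/(\varepsilon^2q)$ planes.

*Proof.* Extend each $w^{d/2}y_\Pi$ to a tensor codeword on its grid plane. If two extensions disagree on a grid line that meets the box, then the corresponding line is a conflict, since it has $q-1>d$ points.

Call a plane *heavy* if it contains at least $\varepsilon q/3$ conflicts, and *light* otherwise. The number $H$ of heavy planes is at most $6\kappa/(\varepsilon q)$.

We claim that any two nonparallel light planes agree on their common grid line. Otherwise they differ at $\varepsilon q$ or more points, and the third grid plane through each such point disagrees with one of them. At most two of these third planes meet one of the original two in a grid line made of holes. So one of the original planes contains at least $(\varepsilon q-2)/2\ge\varepsilon q/3$ conflicts, a contradiction.

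Suppose every direction has at least $d+1$ light planes. Interpolate $d+1$ parallel light planes to a word $F$ of the triple tensor code. A light plane in another direction agrees with $F$ on $d+1$ parallel grid lines, and hence everywhere. The same argument then covers the remaining light planes of the first direction. So $y=w^{-d/2}F|_S$ fails on at most $H$ planes.

Otherwise $H\ge|\Omega|-d\ge\varepsilon|\Omega|$. Then the box has only $3|\Omega|\le3H/\varepsilon$ planes, and any $y$ will do. ∎

A *system of views* assigns a word $y_S\in C(S)$ to every box $S$. A plane is *bad* if the views of its two boxes disagree on it. The system is *locally minimal* if no change of a single view reduces the number of bad planes.

Assume from now on that $\varepsilon\ge20q^{-1/36}$. Then $\lambda\le\varepsilon^3/1000$.

**Lemma 10.** In a locally minimal system, either no plane is bad, or at least an $\varepsilon^3/1000$ fraction of the planes of some type are bad.

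*Proof.* Let $b_J(g)$ be the indicator that the plane $gK_J$ is bad. Put $\mu=\max_J\mathbb E\,b_J$ and $\eta=\mu^2+\lambda\mu$. For a box type $I$, let $\mathsf A_I$ average over the cosets of $K_I$. For a plane type $J\subset I$, put $\beta_{I,J}=\mathsf A_Ib_J$.

Fix a box of type $I=\{e,e',e''\}$. Give each of its planes the restriction of the view of the *other* box containing that plane. Suppose a line of colour $e$ is a conflict. Then the boxes of types $\{e,\bar e',e''\}$ and $\{e,e',\bar e''\}$ through the line disagree on it. So one of them disagrees there with the box of type $\{e,\bar e',\bar e''\}$. Hence the plane of type $\{e,\bar e'\}$ or of type $\{e,\bar e''\}$ through the line is bad.

The box has $|\Omega|$ planes of each type and $q|\Omega|$ lines of each colour. So Lemma 9 and local minimality give the pointwise bound
$$\beta_{I,J}\le\frac{18}{\varepsilon^2}\sum_{e,e'\in I,\ e\ne e'}\mathsf A_Ib_{\{e,\bar e'\}},$$
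where the sum has six terms.

Take the inner product with $\beta_{I,J'}$. This function is fixed by $\mathsf A_I$, is $T_{e'}$-invariant, and has mean at most $\mu$. The function $b_{\{e,\bar e'\}}$ is $T_{\bar e'}$-invariant. By Lemma 8,
$$\langle\beta_{I,J},\beta_{I,J'}\rangle\le108\,\eta/\varepsilon^2.$$
Two planes of different types in a box share at most one line. So for distinct $J,J'\subset I$ we have $\mathsf A_I(b_Jb_{J'})\le(|\Omega|/q)\beta_{I,J}\beta_{I,J'}$, and therefore
$$\langle b_J,b_{J'}\rangle\le216\,\eta/\varepsilon^2.\tag{6}$$

Now let $J=\{e,e'\}$ attain $\mu$. On a bad plane of this type, the difference of the two views comes from a nonzero tensor codeword. It is therefore nonzero on at least $q-d=\varepsilon q$ of the plane's $q$ lines of colour $e$.

The four boxes through such a line form a cycle, so another of the four planes through the line is bad. Thus
$$\varepsilon\mu\le\langle b_J,b_{\{e,\bar e'\}}\rangle+\langle b_J,b_{\{e,e''\}}\rangle+\langle b_J,b_{\{e,\bar e''\}}\rangle\le433\,\eta/\varepsilon^2,$$
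by Lemma 8 for the first term and (6) for the other two. If $\mu>0$, it follows that $\mu\ge\varepsilon^3/433-\lambda\ge\varepsilon^3/1000$. ∎

*Proof of part 3 of Theorem 1.* The checks were described in Section 3. Suppose $f$ violates $V$ of them. Each check belongs to at most four boxes. So $f|_S\in C(S)$ for all but at most $4V$ boxes $S$, where we use Lemma 7 if $d\le q/2-2$.

Give these exceptional boxes the view $0$, and give every other box the view $f|_S$. There are at most $4V\cdot3(q+1)\le15qV$ bad planes. Repeatedly change one view so as to reduce this number. After at most $15qV$ changes the system is locally minimal.

Each type has at least $|G|/q^2$ planes. If $15qV<\varepsilon^3|G|/(1000q^2)$, then Lemma 10 shows that no bad plane remains. The eight boxes through any point are connected by planes through that point, so the views glue to a codeword. This codeword differs from $f$ only on exceptional or changed boxes, and hence in at most $(4+15q)Vq^3\le16q^4V$ positions.

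Otherwise $|G|\le15000\,q^3V/\varepsilon^3\le16q^4V$.

In both cases $V\ge|G|\operatorname{dist}(f,C_{n,d})/(16q^4)$. There are at most $7|G|$ checks, so the violated fraction is at least $\operatorname{dist}(f,C_{n,d})/(112q^4)$. This completes the proof of Theorem 1. ∎
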